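\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\ve{{\varepsilon}}
\newcommand\mb{{\mathfrak b}}
\newcommand\sx{{\mathsf x}}
\newcommand\sy{{\mathsf y}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\Bl{{\mathrm{Bl}}}

\begin{document}
\title[Cluster reflections and wandering Fatou components]
{Cluster reflections and wandering Fatou components on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct automorphisms of smooth complex projective rational surfaces which have positive entropy and a wandering Fatou component. We also obtain automorphisms with infinitely many attracting periodic orbits. The surfaces come from the realization of Weyl group reflections by mutations along oriented circles in a quiver. We show that the commutator of a product of such reflections with a suitable de Jonqui\`eres map, which need not preserve area, is an automorphism of a blow-up of $\P^1\times\P^1$. Iterates of these commutators approximate any polynomial automorphism of $\C^2$ on any compact set.
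\end{abstract}

\maketitle

\section{Introduction}

The {\em Fatou set} of a holomorphic map is the largest open set on which its iterates form a normal family. Sullivan proved in 1985 that a rational map of $\P^1$ has no {\em wandering} Fatou component \cite{Su85}. In higher dimension this fails. Wandering components were found for polynomial endomorphisms of $\C^2$ in \cite{ABDPR16}, for polynomial automorphisms of $\C^4$ in \cite{HP21}, and for polynomial automorphisms of $\C^2$ by Berger and Biebler \cite{BB23}. Earlier, Buzzard \cite{Bu97} had found polynomial automorphisms of $\C^2$ with infinitely many attracting periodic orbits, a complex version of the phenomenon of Newhouse \cite{Ne74}.

To our knowledge, both questions have remained open for automorphisms of {\em compact} complex surfaces; see \cite{Ca14} for a survey of their Fatou sets. By \cite{Ca99}, a surface with an automorphism of positive entropy is either rational, or bimeromorphic to a torus, a K3 surface or an Enriques surface. In the last three cases there is an invariant volume of finite mass, which excludes wandering open sets and attracting orbits. So the problem is about rational surfaces. There the known Fatou components include Siegel discs and attracting basins \cite{Mc07} and rotation domains \cite{BK12}. The examples of \cite{Bu97,BB23} do not apply, because a H\'enon map is not an automorphism of any compactification. Automorphisms of rational surfaces require coincidences among orbits of indeterminacy points. Continuous families of them exist \cite{BK10,Le21,CD23}, but the dynamics in those families cannot be freely prescribed.

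In this paper we prove that there are automorphisms of smooth projective rational surfaces with positive entropy and a wandering Fatou component, and others with infinitely many attracting periodic orbits (Theorem \ref{thm:main}). They occur densely in one family with thirteen parameters. The component is wandering both when the Fatou set is defined by forward iterates and when it is defined by all iterates.

Our starting point is the cluster realization of Weyl groups by Inoue \cite{In20} and Inoue, Ishibashi and Oya \cite{IIO19}. There an oriented circle $P$ in a quiver gives a mutation sequence $R(P)$ which acts as a reflection. We use circles of length two. A product $\phi$ of many such reflections is a birational map of $\P^1\times\P^1$ which exchanges two sets of blown-up points on two lines, and it contains a nearly arbitrary rational function. We pair it with a de Jonqui\`eres map $g$ which fixes these two lines and does not preserve area. The commutator of $\phi$ and $g$ brings all blown-up points back, so it is an automorphism (Theorem \ref{thm:commutator}). Runge's theorem then shows that its iterates can imitate any polynomial automorphism of $\C^2$, and even several different ones on different sets (Theorem \ref{thm:approx}).

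Several other ideas are borrowed. Mutations are interpreted as elementary transformations of blown-up surfaces in \cite{GHK15}. That maps which fix each other's base points lift to a common blow-up is the principle of the constructions of Blanc \cite{Bl08} and Lesieutre \cite{Le21}. Approximation by shears goes back to Anders\'en and Lempert \cite{AL92}. The dynamical mechanism in \S 4 is that of Colli and Vargas \cite{CV01} and Kiriki and Soma \cite{KS17}, and the way to run it with finitely many parameters is due to Berger and Biebler \cite{BB23}. Since we are free to choose the model, we can give a short and self-contained proof of what we need from it.

\subsection*{Contents of the paper}

In \S 2 we recall the reflections $R(P)$ and fix the notation for birational maps and Fatou sets. In \S 3 we construct the automorphisms and prove the approximation theorem. In \S 4 we apply it to wandering components and attracting orbits.

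\section{Notation and Definitions}

We write $\Delta(c,r)$ for the closed disc in $\C$ with center $c$ and radius $r$, and $\Delta(r):=\Delta(0,r)$. Let $S:=\P^1\times\P^1$, with coordinates $(z_1,z_2)$.

\subsection{Reflections along oriented circles}\label{subsec:reflection}

For a quiver with exchange matrix $(\ve_{ij})$, the mutation $\mu_k$ sends the variable $X_k$ to $X_k^{-1}$, and $X_i$ to $X_i(1+X_k^{-\mathrm{sgn}(\ve_{ik})})^{-\ve_{ik}}$ for $i\neq k$. An oriented circle $P$ of length two is a pair of vertices $v,v'$, whose two arrows cancel. The reflection of \cite{In20,IIO19} is then $R(P)=(v,v')\circ\mu_{v'}\mu_v$.

Consider the quiver with a vertex $u$, circles $P_i=\{v_i,v_i'\}$ for $1\le i\le n$, and arrows $v_i'\to u\to v_i$. Each $R(P_i)$ preserves it and acts by
$$
X_{v_i}\mapsto X_{v_i'}^{-1},\qquad X_{v_i'}\mapsto X_{v_i}^{-1},\qquad
X_u\mapsto X_u\,\frac{1+X_{v_i'}}{1+X_{v_i}^{-1}} .
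$$
Put $X_u=z_2$, $X_{v_i}=-z_1/a_i$ and $X_{v_i'}=-b_i/z_1$ with $a_i,b_i\in\C^\times$. Then $R(P_1)\cdots R(P_n)$ interchanges $a_i$ and $b_i$ for all $i$, and acts on $S$ as
\begin{equation}\label{eq:phi}
\phi(z_1,z_2)=(z_1,A(z_1)z_2),\qquad A(z_1)=\prod_{i=1}^n\frac{z_1-b_i}{z_1-a_i}.
\end{equation}
If the product of the Casimir functions $X_{v_i}X_{v_i'}=b_i/a_i$ is $1$, then $A(0)=A(\infty)=1$. Every rational function $A$ with these two values arises in this way.

\subsection{Base ideals}

Let $\psi$ be a birational map of $S$ which preserves one of the coordinates. Write its other coordinate as $s_1/s_0$, where $s_0,s_1$ are sections of a line bundle with no common curve of zeros. They generate an ideal sheaf $\mb(\psi)$ of finite colength, the {\em base ideal}. The blow-up $\Bl_{\mb(\psi)}S$ is the closure of the graph of $\psi$. Hence $\psi$ lifts to an isomorphism
\begin{equation}\label{eq:graph}
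\Bl_{\mb(\psi)}S\xrightarrow{\ \sim\ }\Bl_{\mb(\psi^{-1})}S .
\end{equation}

\subsection{Fatou components}

For an automorphism $f$ of a compact complex surface, let $\mathrm{Fat}^+(f)$ be the largest open set on which $(f^n)_{n\ge0}$ is a normal family. Set $\mathrm{Fat}(f):=\mathrm{Fat}^+(f)\cap\mathrm{Fat}^+(f^{-1})$. The map $f$ permutes the connected components of each of these sets. A component $\Omega$ is {\em wandering} if $f^m(\Omega)\neq\Omega$ for all $m\geq1$. A component of $\mathrm{Fat}(f)$ which lies in a wandering component of $\mathrm{Fat}^+(f)$ is itself wandering.

\section{Realization of polynomial dynamics on rational surfaces}

\subsection{The commutator}

Let $\phi$ be as in \eqref{eq:phi}, and let
$$
g(z_1,z_2)=(\alpha(z_2)z_1+\beta(z_2),\,z_2)
$$
with rational functions $\alpha,\beta$. Fix $d\ge1$ such that $\alpha$ and $\beta$ are quotients of homogeneous polynomials of degree $d$ with a common denominator.

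\begin{thm}\label{thm:commutator}
Assume the following.
\begin{enumerate}
\item[(i)] $\alpha(0)=\alpha(\infty)=1$ and $\beta(0)=\beta(\infty)=0$.
\item[(ii)] $\beta$ vanishes at the zeros of $\alpha$, and is regular at the poles of $\alpha$.
\item[(iii)] $A-1$ vanishes to order at least $2d$ at $0$ and at $\infty$.
\end{enumerate}
Then there are a smooth projective surface $M$ and a birational morphism $M\to S$, which is an isomorphism over $(\C^\times)^2$, such that $g^{-1}\phi^{-1}g\phi$ lifts to an automorphism of $M$.
\end{thm}

\begin{proof}
Let $L_1=\{z_1=0\}\cup\{z_1=\infty\}$ and $L_2=\{z_2=0\}\cup\{z_2=\infty\}$. We first locate the base points.

At a point of $\{z_2=0\}$, the ideal $\mb(\phi^{\pm1})$ is generated by $z_2$ and a function of $z_1$. The same holds on $\{z_2=\infty\}$ with $z_2^{-1}$, and there are no other base points. So $\mb(\phi^{\pm1})$ contains the ideal of $L_2$.

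Now consider $\alpha z_1+\beta$ and $(z_1-\beta)/\alpha$ along a line $z_2=c$. If $c$ is a zero of $\alpha$, the first function can be indeterminate only at $z_1=\infty$, and the second only at $z_1=\beta(c)=0$. If $c$ is a pole of $\alpha$, the first can be indeterminate only at $z_1=0$, and the second only at $z_1=\infty$. If $c$ is a pole of $\beta$, then $\alpha(c)\in\C^\times$ by (ii), and both can be indeterminate only at $z_1=\infty$. For the remaining $c$ there is no indeterminacy. Thus the base points of $g^{\pm1}$ lie on $L_1$. The two pencils have bidegree $(1,d')$ with $d'\le d$, so $\mb(g^{\pm1})$ has colength at most $2d$. It therefore contains the $2d$-th power of the ideal of $L_1$.

For $i,j\in\{\pm1\}$, let $M_{i,j}$ be the blow-up of $S$ along the product $\mb(\phi^i)\mb(g^j)$. We claim that $\phi$ lifts to an isomorphism $M_{1,j}\to M_{-1,j}$. By (iii), $S$ is covered by the open sets $U=S\setminus L_1$ and $U'=\{A(z_1)\neq0,\infty\}$. Both are unions of fibers of $z_1$, which $\phi$ preserves. Over $U$ the ideal $\mb(g^j)$ is trivial, and the claim is \eqref{eq:graph}. On $U'$ the ideals $\mb(\phi^{\pm1})$ are trivial and $\phi$ is an automorphism. By (iii) it is congruent to the identity modulo the $2d$-th power of the ideal of $L_1$, hence modulo $\mb(g^j)$. So it preserves $\mb(g^j)$ and lifts to the blow-up. The two lifts agree on a dense open set, and the claim follows.

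In the same way, $g$ lifts to an isomorphism $M_{i,1}\to M_{i,-1}$. Here we use $S\setminus L_2$ and the open set where $\alpha(z_2)\neq0,\infty$ and $\beta(z_2)\ne\infty$. By (i), the latter contains $L_2$ and $g$ is the identity on $L_2$, so $g$ preserves $\mb(\phi^i)$ there.

We obtain a loop of isomorphisms
$$
M_{1,1}\xrightarrow{\ \phi\ }M_{-1,1}\xrightarrow{\ g\ }M_{-1,-1}
\xrightarrow{\ \phi^{-1}\ }M_{1,-1}\xrightarrow{\ g^{-1}\ }M_{1,1}.
$$
Let $M$ be the minimal resolution of the normalization of $M_{1,1}$. Every automorphism of $M_{1,1}$ lifts to $M$. The map $M\to S$ is an isomorphism away from $L_1\cup L_2$.
\end{proof}

\begin{remark}
If $\beta=0$, then $g$ is also a product of reflections $R(P)$, and the commutator preserves $dz_1\wedge dz_2/z_1z_2$. The term $\beta$ is what allows us to contract area. Note that the conditions are not circular: (i) and (ii) do not involve $A$, so $A$ can be chosen last.
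\end{remark}

\subsection{Approximation}

We use coordinates $(x,y)$ on $\C^2$. Let $I$ be a finite set. For $a\in I$, let $K_a\subset\C^2$ be a compact set and let $h_a$ be a polynomial automorphism of $\C^2$. For $p=(p_a)\in\Delta(1)^I$, put $h_{a,p}:=h_a+(p_a,0)$.

\begin{thm}\label{thm:approx}
Assume that the $x$-projections of the sets $K_a$ lie in pairwise disjoint closed discs, and that the same holds for the $y$-projections of the sets $h_a(K_a)$. Let $\tau>0$. Then there is an open bidisc $B$ containing all $K_a$ and $h_{a,p}(K_a)$, and for each $p\in\Delta(1)^I$ there are
\begin{itemize}
\item a smooth projective rational surface $M_p$ with an automorphism $f_p$,
\item a holomorphic open embedding $\iota_p:B\to M_p$,
\end{itemize}
with the following property. The map $F_p:=\iota_p^{-1}f_p\,\iota_p$ is defined and holomorphic in $(x,y,p)$ near $K_a\times\Delta(1)^I$, and $|F_p-h_{a,p}|<\tau$ on this set, for every $a\in I$.
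\end{thm}

When $I$ has one element, the assumption is empty. The proof uses the following form of Runge's theorem.

\begin{lem}\label{lem:runge}
Let $L\subset\P^1$ be a finite disjoint union of closed Jordan domains. Let $Z$ be a finite set disjoint from $L$, let $c\notin L\cup Z$, and let $m\ge1$. Then every function holomorphic near $L$ is a uniform limit on $L$ of rational functions which have no pole other than $c$ and vanish to order at least $m$ on $Z$.
\end{lem}

\begin{proof}
Choose a coordinate $t$ on $\P^1$ with $t(c)=\infty$, and put $W=\prod_{e\in Z}(t-t(e))^m$. The complement of $L$ is connected. So the given function divided by $W$ is a uniform limit on $L$ of polynomials in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Call a map {\em vertical} if it has the form $(x,y+b(x))$, and {\em horizontal} if it has the form $(\kappa x+b(y),y)$. Here $b$ is a polynomial and $\kappa\in\C^\times$. These maps generate all affine and triangular automorphisms, hence all polynomial automorphisms of $\C^2$ by Jung's theorem \cite{Ju42}. After inserting identities we may write
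$$
h_a=e_{a,4n}\circ\cdots\circ e_{a,1},
$$
where $n$ does not depend on $a$, and $e_{a,t}$ is vertical for odd $t$ and horizontal for even $t$. The {\em range} of the factor $e_{a,t}$ is the projection of $e_{a,t-1}\cdots e_{a,1}(K_a)$ to the coordinate which $e_{a,t}$ preserves.

We first separate the ranges. Choose translations $T_{a,t}$ with $T_{a,0}=T_{a,4n}=\mathrm{id}$, such that $T_{a,t}T_{a,t-1}^{-1}$ changes only $y$ for odd $t$ and only $x$ for even $t$. Replace $e_{a,t}$ by $T_{a,t}\,e_{a,t}\,T_{a,t-1}^{-1}$. This keeps the type of each factor and the product $h_a$. It translates the ranges with $1<t<4n$ by amounts which we can choose independently. The ranges with $t=1$ and $t=4n$ are the projections in the assumption. We may therefore assume that the range of $e_{a,t}$ lies in the interior of a closed disc $D_{a,t}$, that the discs with odd $t$ are pairwise disjoint, and that the discs with even $t$ are pairwise disjoint. We add $(p_a,0)$ to the last factor $e_{a,4n}$. This changes no range.

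Take an open bidisc $B$ which contains all intermediate images of the $K_a$, for all $p$, and whose projections contain all the $D_{a,t}$. For $x_0$ large and $\epsilon>0$ small, the map
$$
\iota(x,y)=(x+x_0,\ e^{\epsilon y})
$$
embeds $B$ in $(\C^\times)^2$. In the coordinates $(z_1,z_2)$, a vertical map multiplies $z_2$ by a nowhere vanishing holomorphic function of $z_1$. A horizontal map sends $z_1$ to $\kappa z_1$ plus a holomorphic function of $z_2$. Each disc $D_{a,t}$ becomes a closed Jordan domain in $\C^\times$.

Now prescribe $\phi$ and $g$ over these domains by
$$
\phi=e_{a,t}\ \ (t\equiv1),\qquad g=e_{a,t}\ \ (t\equiv2),\qquad
\phi=e_{a,t}^{-1}\ \ (t\equiv3),\qquad g=e_{a,t}^{-1}\ \ (t\equiv0),
$$
where congruences are modulo $4$. This prescribes holomorphic functions $A$, $\alpha$, $\beta$ on disjoint unions of Jordan domains. The functions $A$ and $\alpha$ have no zeros and do not depend on $p$. The function $\beta$ has the form $\beta_0+\sum_ap_a\beta_a$.

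We approximate these functions by Lemma \ref{lem:runge} in three steps.
\begin{enumerate}
\item Approximate $\alpha-1$, with $Z=\{0,\infty\}$. The resulting $\alpha$ has no zero on the domains.
\item Approximate $\beta_0$ and the $\beta_a$, where $Z$ consists of $0$, $\infty$ and the zeros of $\alpha$, and where $c$ is not a pole of $\alpha$. Now one integer $d$ serves for all $p$.
\item Approximate $A-1$, with $Z=\{0,\infty\}$ and $m=2d$.
\end{enumerate}
The resulting maps $\phi$ and $g_p$ satisfy the assumptions of Theorem \ref{thm:commutator} for every $p$. Let $M_p$ be the surface given there, let $\iota_p$ be the lift of $\iota$, and put
$$
f_p:=(g_p^{-1}\phi^{-1}g_p\phi)^n .
$$
Suppose that the approximations are close enough. By induction on $t$, the $t$-th of the $4n$ factors of $f_p$, acting on the successive images of $\iota(K_a)$, is evaluated over $D_{a,t}$. There it is regular and as close as we wish to $e_{a,t}$, uniformly in $p$. This proves the theorem.
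\end{proof}

\section{Application to Fatou components}

\subsection{The model}

We fix the constants
$$
\lambda=1/50,\qquad b=\lambda^{41},\qquad r=0.0112,
$$
and the points
$$
\cD=\{a\in0.023\,\Z[\sqrt{-1}];\ |a|\le1\},\qquad
q_s=1.03\,e^{2\pi\sqrt{-1}\,s/15}\quad(0\le s\le14).
$$
Let $I=\cD\cup\{q_0,\ldots,q_{14}\}$. The discs $\Delta(a,r)$ for $a\in I$ are pairwise disjoint and lie in the interior of $\Delta(1.05)$. Put $K_a=\Delta(a,r)\times\Delta(1.12)$ for $a\ne q_{14}$, and $K_{q_{14}}=\Delta(q_{14},r)\times\Delta(q_{14},r/2)$. For $p=(p_1,\ldots,p_{13})\in\Delta(1)^{13}$, define
\begin{equation}\label{eq:model}
h_{a,p}(x,y)=
\begin{cases}
(100(x-a),\ a+y/100) & a\in\cD,\\
(100(x-a),\ a+by) & a=q_0,\\
(y+p_s+(x-a)^2,\ x) & a=q_s,\ 1\le s\le13,\\
(100(x-a),\ a+2(y-a)) & a=q_{14}.
\end{cases}
\end{equation}
These are a horseshoe, a strongly dissipative branch, thirteen {\em folds}, and a repelling branch. In each case $h_{a,p}(K_a)\subset\C\times\Delta(a,r)$. So Theorem \ref{thm:approx} applies, with the unused parameters set to zero. We obtain $M_p$, $f_p$ and $F=F_p$, and we identify $B$ with its image in $M_p$. Let $\Pi=\{p;\ |p_s|<1/2\text{ for all }s\}$.

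\begin{thm}\label{thm:main}
If $\tau$ is small enough, the automorphisms $f_p$ of the smooth projective rational surfaces $M_p$ have the following properties.
\begin{enumerate}
\item For all $p\in\Pi$, the topological entropy of $f_p$ is positive.
\item For $p$ in a dense subset of $\Pi$, both $\mathrm{Fat}^+(f_p)$ and $\mathrm{Fat}(f_p)$ have a wandering component.
\item For $p$ in a residual subset of $\Pi$, the map $f_p$ has infinitely many attracting periodic orbits.
\end{enumerate}
\end{thm}

The rest of this section is the proof. The constants implied by $O(\cdot)$ depend only on the model \eqref{eq:model}. They do not depend on $\tau$, on $p$, or on the words introduced below. We take $\tau$ small compared with these constants.

\subsection{Orbits along words}

A {\em word} is a finite sequence $w=a_1\cdots a_n$ in the alphabet $\cA=\cD\cup\{q_0\}$. We write $|w|=n$, and $m(w)$ for the number of letters $q_0$ in $w$. Following a standard device (see for example \cite{PY09}), we describe an orbit by its final $x$-coordinate and its initial $y$-coordinate.

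\begin{lem}\label{lem:cross}
For a word $w=a_1\cdots a_n$ and $(x,y)\in\Delta(1.1)^2$, there is an orbit $(x_t,y_t)_{0\le t\le n}$ of $F$ with $(x_{t-1},y_{t-1})\in K_{a_t}$, $x_n=x$ and $y_0=y$. The functions $\sx_w(x,y):=x_0$ and $\sy_w(x,y):=y_n$ are holomorphic in $(x,y,p)$. They take values in $\Delta(1.05)$ if $n\ge1$, and they satisfy the following.
\begin{enumerate}
\item Up to $O(\tau)$, $\sx_w$ is an affine function of $x$ and $\sy_w$ is an affine function of $y$, with coefficients independent of $p$. Also $\partial_y\sx_w=O(\tau)$ and $\partial_x\sy_w=O(\tau)$.
\item $\lambda^{2n}\le|\partial_x\sx_w|\le\lambda^n$ and $|\partial_y\sy_w|\le\min(\lambda^n,\lambda^{40m(w)})$.
\item Put $\rho_w=\partial_x\sx_w(0,0)$ and $\sigma_w=\partial_y\sy_w(0,0)$. On $\Delta(1.05)^2$ we have
$$
\partial_x\sx_w=\rho_w(1+O(\tau)),\qquad \partial_y\sy_w=\sigma_w(1+O(\tau)).
$$
For $a\in\cD$ we have $100\rho_{wa}=\rho_w(1+O(\tau))$ and $100\sigma_{aw}=\sigma_w(1+O(\tau))$.
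\end{enumerate}
\end{lem}

\begin{proof}
For a single letter $a$, Rouch\'e's theorem gives the two functions on $\Delta(1.115)^2$:
$$
\sx_a=a+x/100+O(\tau),\qquad \sy_a=a+b_ay+O(\tau).
$$
Here $b_a=1/100$ for $a\in\cD$, and $b_{q_0}=b$. By the Cauchy estimates, the errors are $O(\tau)$ in the $C^1$ norm on $\Delta(1.11)^2$. For a general word the orbit is a solution of
$$
x_{t-1}=\sx_{a_t}(x_t,y_{t-1}),\qquad y_t=\sy_{a_t}(x_t,y_{t-1})\qquad(1\le t\le n).
$$
The right hand sides define a contraction of $\Delta(1.11)^{2n}$ in the maximum norm, with ratio less than $\lambda$ and with image in $\Delta(1.05)^{2n}$. Its fixed point is unique, is holomorphic in $(x,y,p)$, and is $O(\tau)$-close to the fixed point for the model. Together with the Cauchy estimates this gives (1).

Let $w=uv$, and let $(x_*,y_*)$ be the point of the orbit between $u$ and $v$. Then
\begin{equation}\label{eq:compose}
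x_*=\sx_v(x,y_*),\quad y_*=\sy_u(x_*,y),\quad
\sx_w=\sx_u(x_*,y),\quad \sy_w=\sy_v(x,y_*).
\end{equation}
Put $J=1-\partial_y\sx_v\cdot\partial_x\sy_u=1+O(\tau)$. Differentiating, we get
$$
\partial_xx_*=\partial_x\sx_v/J,\quad \partial_yy_*=\partial_y\sy_u/J,\quad
\partial_x\sx_w=\partial_x\sx_u\,\partial_x\sx_v/J,\quad
\partial_y\sy_w=\partial_y\sy_u\,\partial_y\sy_v/J .
$$
So each letter $a$ contributes a factor $(1+O(\tau))/100$ to $\partial_x\sx_w$, and a factor $b_a(1+O(\tau))$ to $\partial_y\sy_w$. This gives (2).

Let $\Lambda_w$ be the logarithm of the quotient of $\partial_x\sx_w$ by its value in the model. If $v$ is a single letter, then $\Lambda_w(x,y)-\Lambda_u(x_*,y)$ is holomorphic and $O(\tau)$ on $\Delta(1.1)^2$, and $|\partial_xx_*|\le\lambda$. Hence, with suprema over $\Delta(1.05)^2$,
$$
\sup|\partial_x\Lambda_w|\le\lambda\sup|\partial_x\Lambda_u|+O(\tau).
$$
By induction $\partial_x\Lambda_w=O(\tau)$. Taking instead $u$ to be a single letter, we get $\partial_y\Lambda_w=O(\tau)$. The same argument applies to $\partial_y\sy_w$. This proves the first assertion of (3), and the second then follows from the product formulas.
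\end{proof}

\subsection{Tangencies at the folds}

Fix $s\in\{1,\ldots,13\}$, and write $F=(F^1,F^2)$ on $K_{q_s}$. Given words $u,v$ and a point $x'\in\Delta(1.05)$, put $Y(x)=\sy_u(x,0)$ and $X(y)=\sx_v(x',y)$. For $x\in\Delta(q_s,r/2)$ define
\begin{equation}\label{eq:G}
G(x)=F^1(x,Y(x))-X\bigl(F^2(x,Y(x))\bigr).
\end{equation}
By Lemma \ref{lem:cross}(1),
\begin{equation}\label{eq:G-shape}
G(x)=(x-q_s)^2+p_s+\mathrm{const}+O(\tau),
\end{equation}
where the constant depends only on $u$, $v$ and $x'$. So $G$ has a unique critical point in $\Delta(q_s,r/4)$. We denote it by $\xi_s(u,v,x')=q_s+O(\tau)$, and we denote the critical value by $E_s(u,v,x')$. The latter vanishes when the image of the curve $y=Y(x)$ is tangent to the curve $x=X(y)$.

Let $\tilde X,\tilde Y,\tilde G,\tilde\xi,\tilde E$ belong to another triple $(\tilde u,\tilde v,\tilde x')$. Then
\begin{equation}\label{eq:dG}
\tilde G(x)-G(x)=(1+O(\tau))(\tilde Y-Y)(x)-(\tilde X-X)\bigl(F^2(x,\tilde Y(x))\bigr).
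\end{equation}
For $0\le t\le1$ the function $(1-t)G+t\tilde G$ also has the form \eqref{eq:G-shape}. If $\xi_t$ is its critical point, then
\begin{equation}\label{eq:dE}
\tilde E-E=\int_0^1(\tilde G-G)(\xi_t)\,dt,\qquad \tilde\xi-\xi=O(\sup|\tilde G-G|).
\end{equation}
Combining this with \eqref{eq:compose} and Lemma \ref{lem:cross}(2), we obtain two estimates.
\begin{enumerate}
\item[(a)] Suppose that $u,\tilde u$ are equal or have the same last $\ell$ letters, and that $v,\tilde v$ have the same first $\ell$ letters. Then $|\tilde\xi-\xi|+|\tilde E-E|=O(\lambda^\ell)$.
\item[(b)] If $u=\tilde u$ and $v=\tilde v$, then $|\tilde\xi-\xi|+|\tilde E-E|=O(\lambda^{|v|}|\tilde x'-x'|)$.
\end{enumerate}

The next lemma is a version of the persistent tangencies of \cite{Ne74,Bu97}.

\begin{lem}\label{lem:tangency}
For every $p\in\Pi$, every $s\in\{1,\ldots,13\}$ and every $\ell\geq1$, there are words $u_0,v_0$ of length $\ell$ with the following property. If $u$ ends with $u_0$ and $v$ begins with $v_0$, then $E_s(u,v,x')=O(\lambda^\ell)$ for all $x'\in\Delta(1.05)$.
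\end{lem}

\begin{proof}
We build words $u,v$ with letters in $\cD$, keeping the inequalities
\begin{equation}\label{eq:cover}
|e|\le0.9\,(|\rho_v|+|\sigma_u|),\qquad 1/101\le|\sigma_u/\rho_v|\le101,
\end{equation}
where $e=E_s(u,v,0)$. They hold for the empty words, since then $\rho_v=\sigma_u=1$ and $e=p_s+O(\tau)$.

Replace $v$ by $va$ with $a\in\cD$. By \eqref{eq:compose}, $X(y)$ becomes $\sx_v(a+O(\tau),y)$. By Lemma \ref{lem:cross}(3), \eqref{eq:dG} and \eqref{eq:dE}, the number $e$ becomes $e-\rho_v(a+O(\tau))$. Similarly, if we replace $u$ by $au$, then $e$ becomes $e+\sigma_u(a+O(\tau))$.

Suppose that $t:=|\sigma_u/\rho_v|\le1$. The other case is symmetric, with $u$ extended in place of $v$. Put $z=e/\rho_v$, so that $|z|\le0.9(1+t)$. Every point of $\Delta(0.98)$ is within $0.0163$ of $\cD$. So there is $a\in\cD$ with
$$
|z-a|\le0.0163+\max(0,|z|-0.98)\le0.9\,t+0.008 .
$$
The last inequality uses $t\ge1/101$ if $|z|\le0.98$, and $|z|\le0.9(1+t)$ otherwise. Since $|\rho_{va}|=|\rho_v|(0.01+O(\tau))$, the pair $(u,va)$ again satisfies \eqref{eq:cover}.

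By the second inequality in \eqref{eq:cover}, both words are extended infinitely often, and so $e\to0$. Stop when $|u|,|v|\ge\ell$ and $|e|\le\lambda^\ell$. Let $u_0$ be the last $\ell$ letters of $u$, and let $v_0$ be the first $\ell$ letters of $v$. The lemma now follows from (a).
\end{proof}

\subsection{Itineraries}

An {\em itinerary} is a sequence $(w_j,s_j)_{j\ge0}$ of words $w_j$ and indices $s_j\in\{1,\ldots,13\}$. It describes an orbit which follows $w_0$, passes the fold $s_0$, follows $w_1$, and so on. We require all lengths $n_j=|w_j|$ to be so large that the Lipschitz constant in (b) is at most $1/2$. Then the equations
$$
\xi_j=\xi_{s_j}(w_j,w_{j+1},\xi_{j+1})\qquad(j\ge0)
$$
have a unique solution with all $\xi_j\in\Delta(1.05)$, and it is holomorphic in $p$. Put
$$
E_j=E_{s_j}(w_j,w_{j+1},\xi_{j+1}).
$$
Since $\xi_{j+1}=q_{s_{j+1}}+O(\tau)$, the function $E_j-p_{s_j}$ is constant in $p$ up to $O(\tau)$, by \eqref{eq:G-shape}. The Cauchy estimates give
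\begin{equation}\label{eq:dp}
\partial E_j/\partial p_s=\delta_{s,s_j}+O(\tau)\quad\text{on }\Pi .
\end{equation}
Estimate (a), followed by repeated use of (b), gives the following.
\begin{enumerate}
\item[(c)] Suppose that two itineraries have the same indices, the same words $w_0,\ldots,w_{j-1}$, and the same first $\ell$ letters of $w_j$. Then for all $i<j$ their values of $E_i$ differ by $O(\lambda^\ell)$.
\end{enumerate}

Define $\Phi_j(x,y)=(\sx_{w_j}(x,y),y)$ on $\Delta(1.05)^2$. By Lemma \ref{lem:cross}(3) this is a holomorphic embedding. By construction,
\begin{equation}\label{eq:Phi}
F^{n_j}\Phi_j(x,y)=(x,\sy_{w_j}(x,y)).
\end{equation}

\begin{lem}\label{lem:passage}
There is a constant $C$, depending only on the model, with the following property. Let $0<\gamma,\gamma'\le r/8$, and suppose that
$$
C\bigl(|E_j|+\gamma^2+\lambda^{40m(w_j)}\bigr)\le\lambda^{2n_{j+1}}\gamma' .
$$
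Then the orbit of each point of $\Phi_j\bigl(\Delta(\xi_j,\gamma)\times\Delta(1.05)\bigr)$ follows $w_j$, lies in $K_{q_{s_j}}$ at time $n_j$, and at time $n_j+1$ lies in
$$
\Phi_{j+1}\bigl(\Delta(\xi_{j+1},\gamma'/2)\times\Delta(q_{s_j},r)\bigr).
$$
\end{lem}

\begin{proof}
Let $(x,y)\in\Delta(\xi_j,\gamma)\times\Delta(1.05)$. The point \eqref{eq:Phi} lies in $K_{q_{s_j}}$. Let $(x^+,y^+)$ be its image under $F$. Then $y^+=x+O(\tau)\in\Delta(q_{s_j},r)$. By Lemma \ref{lem:cross}(2), $\sy_{w_j}(x,y)-\sy_{w_j}(x,0)=O(\lambda^{40m(w_j)})$. Let $G$ be the function \eqref{eq:G} for the triple $(w_j,w_{j+1},\xi_{j+1})$. Its critical point is $\xi_j$, so
$$
x^+-\sx_{w_{j+1}}(\xi_{j+1},y^+)=G(x)+O(\lambda^{40m(w_j)})
=E_j+O(\gamma^2)+O(\lambda^{40m(w_j)}).
$$
For large $C$ this has absolute value less than $|\rho_{w_{j+1}}|\gamma'/4$. By Lemma \ref{lem:cross}(3) and Rouch\'e's theorem, there is $x'\in\Delta(\xi_{j+1},\gamma'/2)$ with $\sx_{w_{j+1}}(x',y^+)=x^+$. Thus $(x^+,y^+)=\Phi_{j+1}(x',y^+)$.
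\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\paragraph{\textbf{Entropy}}
By Lemma \ref{lem:cross}, every word of length $n$ is followed by some orbit. The sets $K_a$ are compact and disjoint. Hence the entropy is at least $\log|\cA|$, which proves (1).
\medskip

\paragraph{\textbf{Choice of the parameter}}
Fix $p^{(-1)}\in\Pi$ and a large integer $\ell_0$, and define $\ell_{j+1}=\lfloor3\ell_j/2\rfloor$. Then $\ell_{j+1}\ge4\ell_j/3$, and hence $\ell_{j+13}\ge40\ell_j$. Let $s_j\equiv j+1\pmod{13}$. We start with the itinerary in which $w_j$ consists of $3\ell_j$ letters $q_0$.

We change the words and the parameter in stages $j=0,1,2,\ldots$, keeping the lengths $n_j=3\ell_j$. After stage $j$ we shall have a parameter $p^{(j)}\in\Pi$ such that
\begin{equation}\label{eq:window}
E_i(p^{(j)})=0\qquad\text{for }\max(0,j-12)\le i\le j .
\end{equation}

At stage $j$, apply Lemma \ref{lem:tangency} to $p^{(j-1)}$, $s_j$ and $\ell_j$. Replace the last $\ell_j$ letters of $w_j$ by $u_0$, and the first $\ell_j$ letters of $w_{j+1}$ by $v_0$. Now $E_j(p^{(j-1)})=O(\lambda^{\ell_j})$. By (c), each $E_i$ with $i<j$ has changed by $O(\lambda^{\ell_j})$. So all the functions in \eqref{eq:window} are $O(\lambda^{\ell_j})$ at $p^{(j-1)}$.

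The indices $s_i$ for $i$ in this range are distinct. Consider the map which replaces $p_{s_i}$ by $p_{s_i}-E_i(p)$ for these $i$, the other coordinates being held at their values in $p^{(j-1)}$. By \eqref{eq:dp} it has Lipschitz constant at most $1/2$. So it has a fixed point $p^{(j)}$ with
$$
|p^{(j)}-p^{(j-1)}|=O(\lambda^{\ell_j}),
$$
and this point satisfies \eqref{eq:window}. If $\ell_0$ is large, all these parameters stay in a given neighborhood of $p^{(-1)}$ in $\Pi$.

Let $p=\lim p^{(j)}$. The word $w_j$ is final after stage $j$, and it has $m(w_j)\ge\ell_j$. The value of $E_i$ is zero after stage $i+12$. Each later stage $j$ changes it by $O(\lambda^{\ell_j})$, by (c) and \eqref{eq:dp}. By (c) again, these values converge to the value for the final itinerary and the parameter $p$. Therefore
\begin{equation}\label{eq:small}
E_i=O(\lambda^{\ell_{i+13}})=O(\lambda^{40\ell_i})\qquad(i\ge0).
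\end{equation}

\paragraph{\textbf{The wandering component}}
Put $\gamma_j=\lambda^{20\ell_j}$. By \eqref{eq:small},
$$
|E_j|+\gamma_j^2+\lambda^{40m(w_j)}=O(\lambda^{40\ell_j}),\qquad\text{while}\qquad
\lambda^{2n_{j+1}}\gamma_{j+1}=\lambda^{26\ell_{j+1}}\ge\lambda^{39\ell_j}.
$$
So for large $\ell_0$, Lemma \ref{lem:passage} applies for every $j$, with $\gamma=\gamma_j$ and $\gamma'=\gamma_{j+1}$. Let $U$ be the image under $\Phi_0$ of the interior of $\Delta(\xi_0,\gamma_0)\times\Delta(q_{14},r/2)$. This is a nonempty connected open set, and all its points follow the itinerary forever. Their forward orbits stay in the compact subset $\bigcup_aK_a$ of $B$. By Montel's theorem, $U\subset\mathrm{Fat}^+(f_p)$.

Next, $U$ lies in $V=\Delta(1.1)\times\Delta(q_{14},3r/4)$. The set $V$ contains $K_{q_{14}}$, and it lies in the interior of $h_{q_{14},p}(K_{q_{14}})$. Hence $V\subset F(K_{q_{14}})$ for small $\tau$. Since $f_p$ is injective, $f_p^{-1}(V)\subset V$. So the backward orbits of $U$ are also bounded in $B$, and $U\subset\mathrm{Fat}(f_p)$.

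Let $\Omega$ be the component of $\mathrm{Fat}^+(f_p)$ which contains $U$. It remains to show that $\Omega$ is wandering. Let $t_j=n_0+\cdots+n_j+j$ be the time at which $U$ reaches its $j$-th fold. By \eqref{eq:Phi},
$$
f_p^{t_j}(U)\subset\{(x,\sy_{w_j}(x,y));\ x\in\Delta(\xi_j,\gamma_j),\ y\in\Delta(1.05)\}.
$$
By Lemma \ref{lem:cross}, the diameter of this set tends to zero. A subsequence of $(f_p^{t_j})$ converges on $\Omega$. Its limit is constant on $U$, hence on $\Omega$. Call the constant $\zeta$. It lies in one of the fold boxes $K_{q_1},\ldots,K_{q_{13}}$. For $1\le t\le n_{j+1}$, the set $f_p^{t_j+t}(U)$ lies in $\bigcup_{a\in\cA}K_a$. Since $n_{j+1}\to\infty$, the point $f_p^t(\zeta)$ lies in this union for all $t\ge1$. The union is disjoint from the fold boxes, so $\zeta$ is not periodic.

Suppose that $f_p^m(\Omega)=\Omega$ for some $m\ge1$. For $z\in U$ we have $f_p^m(z)\in\Omega$. Along the subsequence,
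$$
f_p^m(\zeta)=\lim f_p^m\bigl(f_p^{t_j}(z)\bigr)=\lim f_p^{t_j}\bigl(f_p^m(z)\bigr)=\zeta,
$$
which is a contradiction. So $\Omega$ is wandering, and so is the component of $\mathrm{Fat}(f_p)$ which contains $U$. Since $p$ is arbitrarily close to $p^{(-1)}$, this proves (2).
\medskip

\paragraph{\textbf{Attracting orbits}}
Fix $p\in\Pi$ and a large $\ell$. Take $u_0,v_0$ from Lemma \ref{lem:tangency} with $s=1$. Let $w$ be the word made of $v_0$, then $\ell$ letters $q_0$, then $u_0$. Consider the constant itinerary $(w_j,s_j)=(w,1)$. By uniqueness, $\xi_j=\xi$ and $E_j=E$ do not depend on $j$, and $E=O(\lambda^\ell)$. By \eqref{eq:dp} we can make $E=0$ by moving $p_1$ by $O(\lambda^\ell)$.

Lemma \ref{lem:passage} then applies with $\gamma=\gamma'=\lambda^{20\ell}$. It shows that $\Phi_0^{-1}F^{3\ell+1}\Phi_0$ maps the bidisc $\Delta(\xi,\gamma)\times\Delta(1.05)$ into a compact subset of its interior. By the Schwarz lemma such a map has an attracting fixed point. The corresponding orbit of $f_p$ meets $K_{q_1}$ once in $3\ell+1$ steps, so its period is exactly $3\ell+1$. It persists under small changes of $p$, because $F_p$ is holomorphic in $p$ near the boxes.

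Thus, for every $N$, the parameters with an attracting orbit of period greater than $N$ contain an open dense subset of $\Pi$. The intersection of these subsets over $N$ is residual, which proves (3). \qed

\begin{remark}
The surfaces $M_p$ are not explicit. The number of blow-ups is determined by the degrees in Lemma \ref{lem:runge}, and we have not estimated it. We do not know the smallest Picard number of a rational surface which has an automorphism with a wandering Fatou component.
\end{remark}

\end{document}
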